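\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fT}{\mathfrak T}
\newcommand{\Cor}{{\rm Cor}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\coLie}{{\rm coLie}}
\newcommand{\colim}{\mathop{\rm colim}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Multiple polylogarithms and the motivic Lie coalgebra\\ of an algebraically closed field}
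\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf Abstract}. We prove that the motivic Lie coalgebra of an algebraically closed field of characteristic zero, for instance of $\C$, is isomorphic in all weights to the Lie coalgebra of multiple polylogarithms modulo their rational functional equations. This describes mixed Tate motives over such a field by generators and relations. The theorem is unconditional. Granted the Beilinson--Soul\'e vanishing, it gives explicit complexes computing the rational $K$-theory of every field of characteristic zero.

\medskip
{\bf 1. The motivic Lie coalgebra}. The motivic complexes of a field $K$ form a commutative differential algebra, graded by the weight:
$$
\cN(K)=\bigoplus_{n\geq 0}R\Gamma(K,\Q(n)),\qquad H^i(\cN(K))_n=K^{(n)}_{2n-i}(K)_\Q .
$$
Let $Q^i(K)$ be the space of generators of degree $i$ in its minimal model. The quadratic part of the differential turns $\cL(K):=Q^1(K)$ into a graded Lie coalgebra, the {\it motivic Lie coalgebra} of $K$. This is the construction of Bloch and K\v r\'\i\v z [BK]. The Beilinson--Soul\'e conjecture says that $Q^i=0$ for $i\leq 0$. The $K(\pi,1)$ conjecture adds that $Q^i=0$ for $i\geq 2$.

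One has $\cL_1(K)=K^*\otimes\Q$, and by Suslin's theorem [S] the weight two part is governed by the dilogarithm and its five term equation. Goncharov conjectured that this pattern continues: $\cL(K)$ should be spanned by multiple polylogarithms, and all relations should come from their functional equations. See [G1], [G2], and s.~5.8 of [G4], where the question is posed for the Grassmannian polylogarithms. We use the precise formulation given by Charlton, Matveiakin, Radchenko and Rudenko [CMRR].

\medskip
{\bf 2. The Lie coalgebra of multiple polylogarithms}. For $n\geq2$ let $\cA_n(K)$ be the $\Q$-vector space spanned by the tuples $(x_0,\dots,x_n)\in K^{n+1}$, modulo cyclic shifts, affine transformations, and $(0,\dots,0)=(1,0,\dots,0)=0$. Put $\cA_1(K)=K^*\otimes\Q$. Here $(x_0,x_1)$ denotes the class of $x_1-x_0$, and is zero if $x_0=x_1$. The cobracket is
\begin{equation}\label{cob}
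\delta(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}(x_j,\dots,x_{j+i})\wedge(x_j,x_{j+i+1},\dots,x_{j+n}),
\end{equation}
with indices modulo $n+1$.

A point $p\in\mathbb P^1(K)$ gives a specialization map $\Sp_p:\cA(K(t))\to\cA(K)$. One translates the tuple and rescales it by a power of a uniformizer, so that its entries are regular at $p$ and their values are not all equal, and then evaluates.

By induction on $n$, for all fields at once, define $\cP_n(K)$ as the quotient of $\cA_n(K)$ by the elements
$$
\Sp_0(r)-\Sp_1(r),\qquad r\in\cA_n(K(t)),\quad \delta r=0\ \mbox{ in }\Lambda^2\cP(K(t)),\quad n\geq2 .
$$
The class of a tuple is the {\it correlator} $\Cor(x_0,\dots,x_n)$. Correlators and multiple polylogarithms span the same space. The Lie coalgebra $\cP(K)$ is denoted by $\cL^{\rm f}(K)$ in [CMRR], where it is conjectured to be the motivic one.

\medskip
{\bf 3. The main result}. Throughout the paper $F$ is an algebraically closed field of characteristic zero.

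\begin{theorem}\label{main}
a) There is a natural isomorphism of graded Lie coalgebras
$$
\cP(F)\stackrel{\sim}{\longrightarrow}\cL(F),
$$
which is the identity in weight one.

b) $Q^i(F)=0$ for $i\geq2$.
\end{theorem}

Thus mixed Tate motives over $F$, in the sense of [BK], are the finite dimensional graded comodules over $\cP(F)$. The heart of the theorem is the injectivity in a): {\it every motivic relation between multiple polylogarithms comes from functional equations whose arguments are rational functions of one variable}.

\begin{corollary}\label{kth}
Let $k$ be any field of characteristic zero. Suppose that $H^i(\ol k,\Q(m))=0$ for $i\leq0$ and $0<m<n$. Then for all $i\geq1$
$$
K^{(n)}_{2n-i}(k)_\Q\cong H^i\Bigl(\bigl(\Lambda^\bullet\cP(\ol k)\bigr)_n^{{\rm Gal}(\ol k/k)}\Bigr).
$$
\end{corollary}

We do not prove the Beilinson--Soul\'e conjecture, or Theorem \ref{main} for non closed fields. We also do not treat Goncharov's depth conjecture, which would replace multiple polylogarithms by the classical ones in Corollary \ref{kth}.

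\medskip
{\bf 4. Earlier work}. Bolbachan [Bo] showed that polylogarithms compute $K^{(n)}_{n+1}$. Kupers, Rudenko and Sierra [KRS1] used the vanishing theorem of [GKRW] to attach a Lie coalgebra $\cG(K)$ to the homology of the groups $GL_n(K)$. They presented it by correlators and applied it to $K$-theory in weight three. In [KRS2] they identified it with the motivic Lie coalgebra of a number field. That proof rests on the computations of Borel and Borel--Yang, which have no analog for a field like $\C$.

We use the presentation from [KRS1] in an essential way. The truncation in Chapter 5 is a version of the Koszul truncation of [KRS2]. The idea of separating weights by distribution relations and a Vandermonde argument comes from [CGRR]. Proposition \ref{prop3} is a relative of Racinet's theorem on double shuffles [R].

\medskip
{\bf 5. The plan of the proof}. Let $\ol\cP$ be the quotient of $\cP$ by its weight one part. Consider all towers of double covers of the line in which every curve is again rational. In Chapters 3 and 4 we prove that $H^2(\ol\cP)$ vanishes in the colimit over these towers. This is the main step. The colimit is not filtered: a class is cut into pieces, and each piece is killed in a tower of its own.

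In Chapters 5 and 6 we construct a map $\cP\to\cL$, and a Chern character from $K$-theory to the standard complex of $\ol\cP$.

Chapter 7 combines the two. Let $z\neq0$ be an element of the lowest weight in the kernel of $\cP(F)\to\cL(F)$. On a rational curve this kernel consists of constants. Using the Chern character we deduce that $z\wedge{\rm Li}_2(t)$ cannot be killed in rational towers, which contradicts the vanishing theorem.

\medskip
{\it Conventions}. Fields have characteristic zero, and coefficients are rational. For a Lie coalgebra $\cC$, graded by positive weights, we put $\ol\cC=\cC/\cC_1$ and $C(\cC)=\Lambda^\bullet\cC$. A {\it module} over the dual Lie algebra $\mathfrak c$ is a graded $\cC$-comodule with nonnegative weights. So a functional $\gamma$ on $\cC_m$ lowers the weight by $m$. We write $H^*(\mathfrak c;X)$ for the cohomology of $C(\cC;X)=\Lambda^\bullet\cC\otimes X$, and $\mathcal O(\mathfrak c)$ for the functions on the prounipotent group. We use the following case of [MM], Theorem 4.7.

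\smallskip
(MM) {\it Let $B$ be a connected graded commutative Hopf algebra. A surjection $A\to B$ of connected graded $B$-comodule algebras has a section which is a map of comodules and sends $1$ to $1$.}

\section{Polylogarithms on the line}

{\bf 1. Basic properties}. We need the following facts from [CMRR].
\begin{itemize}
\item The maps $\Sp_p$ commute with $\delta$ and descend to $\cP$.
\item An element of $\cP_n(K(t))$, $n\geq2$, with zero cobracket lies in $\cP_n(K)$.
\item $\Cor(x_0,w)=0$ if $w$ is a shuffle product of nonempty words.
\item The elements $I(a;w;b):=\Cor(w,b)-\Cor(a,w)$ have the cobracket of the iterated integrals of [G3].
\end{itemize}
We also need the distribution relation, cf.\ [CMRR], Proposition 12:
\begin{equation}\label{dist}
\Cor(a_0^2,\dots,a_n^2)=\sum_{\pm}\Cor(a_0,\pm a_1,\dots,\pm a_n),\qquad n\geq2 .
\end{equation}
If all $a_i^2$ are equal, this is a shuffle relation. Otherwise join the tuple to $(1,0,\dots,0)$ by a rational family with distinct nonzero squares. By induction on $n$, the difference of the two sides has zero cobracket in this family.

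Let $v$ be the valuation of $K(t)$ at $p$, with the convention $v(0)=0$. Contracting $\delta$ with $v$ we get an operator $\partial_p$. If $\widehat y_j$ is the tuple $y$ with the entry $y_j$ deleted, then
\begin{equation}\label{res}
\partial_p\,y=\sum_j v(y_{j+1}-y_j)\,(\widehat y_{j+1}-\widehat y_j),\qquad \Sp_p\circ\partial_p=0 .
\end{equation}
Indeed, after normalizing $y$, the two tuples in any nonzero term have the same nonconstant reduction.

\medskip
{\bf 2. The field $F(t)$}. Let $K=F(t)$ and $V=(K^*/F^*)\otimes\Q$. The space $V$ has the basis $t-a$, $a\in F$. So the cofree Lie coalgebra $\coLie(V)$ is spanned by words in the letters $a\in F$, modulo shuffles. The projection $K^*\to V$ extends uniquely to a map of Lie coalgebras $\cP(K)\to\coLie(V)$, the {\it symbol}.

\begin{lemma}\label{line}
The symbol of $\Cor(w,t)$ is $w$, and the kernel of the symbol is $\cP(F)$. The map $\cP(K)\to\cP(\ol K)$ is injective.
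\end{lemma}

{\bf Proof}. In (\ref{cob}) for $\Cor(w,t)$, the cuts at $t$ give the deconcatenation of $w$. Every other term has a constant factor. This proves the first claim.

Let $z\in\cP_n(K)$, $n\geq2$, have zero symbol. By induction $\cP(K)=\cP(F)\oplus\coLie(V)$ in lower weights, and $\delta z$ has no component in $\Lambda^2\coLie(V)$. Let $\omega$ be its component in $\cP(F)\otimes\coLie(V)$. The equation $\delta^2z=0$ gives $(1\otimes\delta)\omega=0$, so $\omega\in\cP(F)\otimes V$. The coefficient of $t-p$ in $\omega$ is the constant $\pm\partial_pz$, which is zero by (\ref{res}). Hence $\delta(z-\Sp_0z)=0$, and $z$ is constant.

An element which dies over $\ol K$ has zero symbol, so it lies in $\cP(F)$. The derivation of its vanishing involves finitely many rational functions. Their coefficients lie in a finitely generated $F$-algebra, and evaluation at a general $F$-point gives a derivation over $F$. The lemma is proved.

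\medskip
{\bf 3. The Goncharov Lie coalgebra}. The block sum makes
$$
R(K)=\bigoplus_{n\geq0}C_*(BGL_n(K);\Q)
$$
a graded $E_\infty$-algebra. We place $C_d(BGL_n)$ in weight $n$ and cohomological degree $2n-d$. A tuple is {\it generic} if its entries are distinct.

\begin{theorem}[{[GKRW]; [KRS1], Theorems C.a, C.b}]\label{krs}
Apart from one generator $\sigma$ of weight $1$ and degree $2$, the generators of the minimal model of $R(K)$ have degrees $\leq1$. The Lie coalgebra $\cG(K)$ of generators of degree one is spanned by elements $\Cor(x_0,\dots,x_n)$, for nonconstant tuples. The relations are translation invariance, cyclic symmetry, the shuffle relations, and
\begin{equation}\label{dec}
\Cor(x)-\Cor(y)=\sum\pm\Cor(0,x_{e_1}/y_{e_1},\dots,x_{e_n}/y_{e_n}).
\end{equation}
The sum is over a fixed finite set of trees with vertices $0,\dots,n$ and ordered edges $e_1,\dots,e_n$. Here $x_e=x_i-x_j$ for $e=(i,j)$, and the terms with some $y_e=0$ are omitted. Generic tuples span $\cG(K)$, and on them the cobracket is given by (\ref{cob}).
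\end{theorem}

Taking $x$ proportional to $y$ in (\ref{dec}) gives invariance under dilations for $n\geq2$. So we have a linear surjection $\cA(K)\to\cG(K)$.

For $K=F$ and $K=F(t)$ the rule $\Cor\mapsto\Cor$ defines a surjection of Lie coalgebras $\cG(K)\to\cP(K)$. By Lemma \ref{line} it is enough to check (\ref{dec}) in $\cP(F)$. For general $x,y$ the relation attached to $(x+ty,y)$ involves only generic tuples. Taking its symbol, we see that $\sum\pm e_1\cdots e_n$ is the universal formula for the symbol of a correlator. Therefore for arbitrary $x,y$ the element
$$
\Cor(x+ty)-\sum\pm\Cor(-t,x_{e_1}/y_{e_1},\dots,x_{e_n}/y_{e_n})\in\cP(F(t))
$$
has zero symbol, and so is constant. Comparing $t=0$ and $t=\infty$ gives (\ref{dec}).

\section{The action on words}

In this chapter $K$ is $F$ or $F(t)$, and $\gamma$ is a functional on $\cP_m(K)$. Unless stated otherwise, $m\geq2$.

\medskip
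{\bf 1. The module of words}. Let $\Pi$ be the space spanned by all words $b_1\dots b_n$ with $b_i\in K$, including the empty word $1$. Put $b_0=0$ and $b_{n+1}=1$. The coaction on iterated integrals from $0$ to $1$ ([G3]) makes $\Pi$ a $\cP(K)$-comodule. For any $m\geq1$
\begin{equation}\label{act}
\gamma\cdot(b_1\dots b_n)=\sum_{j-i-1=m}\gamma\bigl(I(b_i;b_{i+1}\dots b_{j-1};b_j)\bigr)\ b_1\dots b_i\,b_j\dots b_n .
\end{equation}

Let $H\subset\Pi$ be spanned by the words which do not begin with $0$, and let $H_+$ be spanned by the nonempty ones among them. We write $s^{-k}w$ for $0^kw$. Then $\Pi=H[s^{-1}]$, where $s$ deletes an initial zero and kills $H$. We use the notation
$$
[x_1,m_1|\dots|x_d,m_d]=(-1)^d\,a_00^{m_1-1}\dots a_{d-1}0^{m_d-1},\qquad x_l=a_l/a_{l-1},\quad a_d=1 .
$$
The $x_l$ are the {\it arguments} of the word. The space $H$ is a commutative Hopf algebra [H]. The coproduct $\Delta$ cuts a word at the bars. The product $*$ is the quasi-shuffle, for instance
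$$
[x,m]*[y,m']=[x,m|y,m']+[y,m'|x,m]+[xy,m+m'] .
$$

For a functional $f$ on $H$ with $f(1)=0$, put $T_f=(f\otimes1)\Delta$. It is a derivation if $f$ kills $H_+*H_+$. Set $f_i^\gamma(w)=\gamma(I(0;0^iw;1))$ for $w\in H_+$.

Apply (\ref{act}) to $0^kw$, $w\in H$. A deleted subword contributes only if it either contains the first letter of $w$ or lies to the right of it. In the first case it must be followed by a nonzero $b_j$, since $I(0;\dots;0)=0$. The terms of the second kind define a coderivation $T^{\rm in}_\gamma$ of $H$. So $\gamma$ acts on $\Pi$ by
\begin{equation}\label{series}
T_\gamma+\sum_{i\geq1}s^i\,T_{f_i^\gamma},\qquad T_\gamma:=T_\gamma^{\rm in}+T_{f_0^\gamma}.
\end{equation}
By coassociativity
\begin{equation}\label{theta}
[T_f,T_\gamma]=T_{f\circ\Theta_\gamma},\qquad \Theta_\gamma:=T^{\rm in}_\gamma+(f_0^\gamma\otimes1-1\otimes f_0^\gamma)\Delta .
\end{equation}

{\bf 2. Two families of identities}. For a word whose arguments are squares in $K$, set
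$$
\varrho[x_1^2,m_1|\dots|x_d^2,m_d]=2^{\sum(m_l-1)}\sum_\pm[\pm x_1,m_1|\dots|\pm x_d,m_d].
$$
This map commutes with $\Delta$. For $i\geq1$ let $\fd_i$ be the space of functionals $f$ on $H$ which kill $1$ and $H_+*H_+$, and satisfy $f=2^if\circ\varrho$ wherever $\varrho$ is defined.

\begin{proposition}\label{prop3}
For $i\geq1$ one has $f_i^\gamma\in\fd_i$ and $\fd_i\circ\Theta_\gamma\subset\fd_i$.
\end{proposition}

{\bf Proof}. By (\ref{dist}), $f_i^\gamma=2^if_i^\gamma\circ\varrho$ for $i\geq0$, and $T^{\rm in}_\gamma$ commutes with $\varrho$. So $\Theta_\gamma$ commutes with $\varrho$. It remains to show, for $w,w'\in H_+$, that $f_i^\gamma(w*w')=0$ and $\Theta_\gamma(w*w')\in H_+*H_+$.

By Lemma \ref{line} we can extend $\gamma$ to $\Omega=\ol K$. Multiply every argument of $w$ and $w'$ by a new variable $u$. We work over $\Omega(u)$, with words whose arguments have the form $xu^e$, where $x\in K^*$ and $e\geq1$. The points $a_l$ of such a word have distinct orders at $u=0$.

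Let first $\beta$ be a functional of weight one. By (\ref{act}) it acts by the sum of three operators. The first is $s$ times multiplication by $-\beta(x_1\cdots x_d)$. The second is $T_f$, where $f[x,1]=-\beta(1-x)$ and $f$ kills all other words. These two are derivations of $*$. The third is the coderivation whose projections to one letter words are
$$
[x,m]\mapsto\beta(x)[x,m-1]\qquad(m\geq2),
$$
$$
[x,m|y,m']\mapsto\bigl(\delta_{m,1}\beta(1-1/x)-\delta_{m',1}\beta(1-y)\bigr)[xy,m+m'-1].
$$
For a coderivation the Leibniz rule can be checked after projection to one letter words. On $[x,m]*[y,m']$ both sides give the coefficient $(1-\delta_{m,1})\beta(x)+(1-\delta_{m',1})\beta(y)$. On $[z,k]*[x,m|y,m']$ both sides give $\delta_{m,1}\beta(1-1/x)-\delta_{m',1}\beta(1-y)$. On all longer products both sides are zero. So the third operator is a derivation too.

Commutators of weight one functionals therefore act by derivations, and they detect the symbol. Hence the failure of the Leibniz rule for any coefficient of (\ref{series}) is measured by elements of $\cP_m(\Omega(u))$ with zero symbol. These are constant by Lemma \ref{line}. At $u=0$ every correlator involved specializes to $\Cor(1,0,\dots,0)=0$. So the Leibniz rule holds for every functional on $\cP_m(\Omega(u))$, in particular for $\gamma'=\gamma\circ\Sp_1$. It follows that all $f_i^{\gamma'}$, $i\geq0$, kill products, and that $\Theta_{\gamma'}$ is a derivation preserving $H_+$.

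Now put $u=1$. The map $\Sp_1$ is the naive substitution, except on a correlator whose entries all become equal. This never happens in $f_i^{\gamma'}$ for $i\geq1$, where both zero and nonzero entries occur. In $\Theta_{\gamma'}$ a correlator $\Cor(b_i,\dots,b_j)$ without zero entries occurs twice, with opposite signs: once with $b_i\dots b_{j-1}$ deleted, and once with $b_{i+1}\dots b_j$ deleted. (If $j=n+1$, then $b_i$ is the new endpoint.) When $b_i,\dots,b_j$ become equal, the two words coincide and the terms cancel. So we obtain the required statements for $\gamma$. The proposition is proved.

\medskip
{\bf 3. A filtration}. Fix an integer $D$. Until the end of Chapter 4 we keep only the weights $\leq D$ of all modules.

Let $M$ be $H$ or $H/\Q$. It is a module over $(H,*)$. On $H/\Q\cong H_+$ the action leaves the last letter alone: $u\cdot[w|x,m]=[u*w|x,m]$. In both cases
\begin{equation}\label{leib}
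T_f(u\cdot x)=T_fu\cdot x+u\cdot T_fx\qquad(f\in\fd_i,\ u\in H,\ x\in M).
\end{equation}
Let $\Fil_jM$ consist of the elements killed by all products $T_{f_1}\cdots T_{f_r}$ with $f_l\in\fd_{i_l}$, $1\leq i_l\leq D$ and $\sum i_l>j$. Thus $\Fil_{-1}M=0$. By (\ref{theta}) and Proposition \ref{prop3}, $T_\gamma$ preserves this filtration. So by (\ref{series}), for $k\geq0$
$$
W^kM:=\bigoplus_{j\geq0}s^{-k-j}\,\Fil_jM
$$
is a $\ol\cP(K)$-subcomodule of $M[s^{-1}]$. It is zero for $k>D$. Up to a shift of weights, all quotients $W^kM/W^{k+1}M$ are the same module
$$
\gr M=\bigoplus_j s^{-j}\,\Fil_jM/\Fil_{j-1}M .
$$
Everything is functorial in $K$.

\medskip
{\bf 4. Raising operators}. We call $u\in H$ a {\it lift} of $y\in H_+$ if
$$
T_fu=f(y)\cdot1\quad(f\in\fd_1),\qquad T_fu=0\quad(f\in\fd_i,\ 2\leq i\leq D).
$$

\begin{lemma}\label{lift}
A word $y$ with arguments in $F^*$ has a lift over $F$. A word $y$ with arguments in $F^*\tau^{\mathbb Z}$ has a lift over $F(\tau^{1/2^r})$ for large $r$. The lift can be taken homogeneous of the same weight as $y$.
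\end{lemma}

{\bf Proof}. Let $H'$ be the Hopf algebra of words with arguments in $F^*$, respectively in $F^*\tau^{\mathbb Z[1/2]}$. The map $\varrho$ is defined on all of $H'$. Put
$$
E_i=H'_+\big/\bigl(H'_+*H'_++(1-2^i\varrho)H'_+\bigr),\qquad E=E_1\oplus\dots\oplus E_D .
$$
The projection $H'\to E$ kills products. So it extends to a map of Hopf algebras $\pi$ from $H'$ to the shuffle algebra of $E$.

Grade the shuffle algebra by $\deg E_i=i$. The component of degree $j$ of $\pi(\varrho y)$ is $2^{-j}$ times that of $\pi(y)$. By the Vandermonde argument each component of $\pi(y)$ lies in $\pi(H')$. The component of degree one is the class $\ol y\in E_1$, which is primitive. Apply (MM) to $H'\to\pi(H')$, and let $u$ be the image of $\ol y$ under the section. Then $(\pi\otimes1)\Delta u=1\otimes u+\ol y\otimes1$, so $u$ is a lift. This identity involves only finitely many square roots. The lemma is proved.

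\medskip
By (\ref{leib}), multiplication by a lift of $y$ sends $\Fil_jM$ to $\Fil_{j+1}M$. Let $m_y$ be the induced operator on $\gr M$. It does not depend on the lift, since the difference of two lifts preserves the filtration. It raises the weight by the weight of $y$ plus one. The operators $m_y$ commute with each other.

\begin{lemma}\label{heis}
If $y$ has a lift, then so does $\Theta_\gamma y$, and on $\gr M$
$$
[\gamma,m_y]=m_{\Theta_\gamma y}+f_1^\gamma(y).
$$
\end{lemma}

{\bf Proof}. Let $u$ be a lift of $y$. By (\ref{theta}), $T_\gamma u$ is a lift of $\Theta_\gamma y$. By (\ref{theta}) and (\ref{leib}), the operator
$$
x\longmapsto T_\gamma(u\cdot x)-(T_\gamma u)\cdot x-u\cdot T_\gamma x
$$
commutes with all $T_f$, $f\in\fd_i$, $i\leq D$. So it preserves $\Fil_jM$, and vanishes as a map to $\Fil_{j+1}M/\Fil_jM$. Thus $[T_\gamma,m_y]=m_{\Theta_\gamma y}$. By (\ref{leib}), the other terms of (\ref{series}) contribute $f_1^\gamma(y)$. The lemma is proved.

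\section{A vanishing theorem for towers of rational curves}

{\bf 1. The statement}. Define a rooted tree of fields $\fT$. The root is $F(t)$. A vertex $F(\tau)$ has one successor $F(\tau')$ for each $p\in F$, where $\tau'^2=\tau-p$. The colimit of vector spaces over $\fT$ is right exact. If all transition maps are injective, then the space at the root injects into the colimit.

Fix a graded coideal $\cI\subset\cP_{\geq2}(F)$, possibly zero. For $K=F$ or $K\in\fT$, let $\fu_K$ be the Lie algebra dual to $\ol\cP(K)/\cI$. For $K\in\fT$, Lemma \ref{line} gives an exact sequence
$$
0\to\ff'_K\to\fu_K\to\fu_F\to0 .
$$
Here $\ff'_K$ is the commutator ideal of the free Lie algebra dual to $\coLie(V)$. So $\ff'_K$ is free.

\begin{theorem}\label{van}
a) $H^i(\fu_F;X)=0$ for $i\geq2$ and any module $X$.

b) $H^i(\fu_K;X)=0$ for $i\geq3$, $K\in\fT$ and any module $X$.

c) For any compatible system of $\fu_K$-modules $X_K$, $K\in\fT$, one has
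$$
\colim_{K\in\fT}H^2(\fu_K;X_K)=0 .
$$
\end{theorem}

It is enough to prove this in weights $\leq D$ for every $D$. Let $M$ be $H$ or $H/\Q$, and put $Z_K=\gr M\otimes X_K$. The operators $m_y$ act on the first factor.

\medskip
{\bf 2. Constant arguments}.

\begin{lemma}\label{const}
$H^i(\fu_F;Z_F)=0$ for $i\geq1$. For $K\in\fT$ the space $H^i(\fu_K;Z_K)$ is naturally a quotient of $H^i(\ff'_K;Z_K)$. In particular it is zero for $i\geq2$.
\end{lemma}

{\bf Proof}. By Lemmas \ref{lift} and \ref{heis}, the elements $1$ and $m_y(1)$, for $y$ defined over $F$, span a submodule of $\gr H$ over $F$. Let $A$ be its symmetric algebra, with $1$ identified with the unit. It is a connected comodule algebra, and the operators $m_y$ give an equivariant action $A\otimes Z_K\to Z_K$. The augmentation of $A$ defines a map of comodule algebras $A\to\mathcal O(\fu_F)$. On indecomposables it sends $m_y(1)$ to $I(0;0y;1)$.

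These elements span $\ol\cP(F)$. Indeed, suppose that $\gamma$ kills them all. Then $\gamma\Cor(0,w,b)$ does not depend on $b\neq0$, for any word $w$ not beginning with $0$. By translations and cyclic symmetry $\gamma$ is constant on generic tuples. By a shuffle relation the constant is zero. Since generic tuples span, $\gamma=0$.

So $A\to\mathcal O(\fu_F)$ is onto, and by (MM) it has an equivariant unital section. Therefore $Z_K$ is a retract of $\mathcal O(\fu_F)\otimes Z_K$, naturally in $K$. It remains to apply Shapiro's lemma. The lemma is proved.

\medskip
{\bf 3. One moving argument}.

\begin{lemma}\label{move}
$\colim_{K\in\fT}H^1(\ff'_K;Z_K)=0$.
\end{lemma}

{\bf Proof}. Filter $Z_K$ by the submodules $A_+^rZ_K$. The filtration is finite and is preserved by all $m_y$. Since $H^1(\ff'_K;-)$ is right exact, we may replace $Z_K$ by a graded piece. So we assume that $m_y=0$ when $y$ is defined over $F$.

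Fix a vertex $K=F(t)$, and write $\ff'=\ff'_K$. For a word $w$ with letters in $F$ and $\gamma\in\ff'$ put $\langle\gamma,w\rangle=\gamma\Cor(w,t)$. For $p\in F$ let $U_p$ be spanned by the nonempty words whose first letter is not $p$, with the action
$$
\gamma\cdot w=\sum_{w=w'w'',\ w'\neq\emptyset}\langle\gamma,w''\rangle\,w' .
$$
It is a cofree comodule over the shuffle algebra of $V$, hence an injective $\ff'$-module. Adding to the action the term $\langle\gamma,pw\rangle\cdot1$, we get an extension of $U_p$ by $\Q$. For any $\ff'$-module $Z$ its boundary map sends an invariant $\xi=\sum w\otimes x_w\in U_p\otimes Z$ to the cocycle
$$
c_\xi(\gamma)=\sum\langle\gamma,pw\rangle\,x_w .
$$

{\it The classes $c_\xi$, for all $p$, span $H^1(\ff';Z)$}. The functor $(U_p\otimes-)^{\ff'}$ is exact and $H^1(\ff';-)$ is right exact. So, filtering $Z$ by the weight, we may assume that $Z=\Q$.

View the shuffle products of letters as monomials $\mu$ in commuting variables. For $\mu\neq1$ one has $\mu=\sum_aa\,(\partial_a\mu)$, where juxtaposition is concatenation. By the Magnus embedding, $H^1(\ff';\Q)$ is spanned by the words $p\mu$ with $\mu\neq1$, hence by the words $pa\mu$. If $a\neq p$, then $a\mu$ is an invariant of $U_p$, because $\ff'$ kills all monomials. So $pa\mu$ has the required form. The case $a=p$ reduces to this one, since $\ff'$ kills
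$$
p\sh(p\mu)=(2+\deg_p\mu)\,pp\mu+\sum_{a\neq p}pa\,(p\sh\partial_a\mu).
$$

{\it For $Z=Z_K$ each $c_\xi$ dies over $F((t-p)^{1/2^r})$ for large $r$}. Put $\tau=t-p$. For $w=b_1\dots b_n\in U_p$ let $y(w)\in H$ be the word with the letters $(b_i-p)/\tau$. Its arguments lie in $F^*\tau^{\mathbb Z}$. So for large $r$ the finitely many $y(w)$ occurring in $\xi$ have lifts.

An element $\gamma$ of $\ff'$, taken over this larger field, kills constants. So it sees only the subwords adjacent to the endpoint. This gives
$$
f_1^\gamma(y(w))=\langle\gamma,pw\rangle,\qquad \Theta_\gamma\,y(w)=y(\gamma\cdot w)+(\mbox{words defined over }F).
$$
The last terms come from $1\otimes f_0^\gamma$, and they act by zero. By Lemma \ref{heis} and the invariance of $\xi$,
$$
\gamma\cdot\sum m_{y(w)}x_w=c_\xi(\gamma).
$$
So $c_\xi$ becomes a coboundary at a vertex of $\fT$. The lemma is proved.

\medskip
{\bf 4. Proof of Theorem \ref{van}}. Apply the two lemmas to the finite filtration of $W^0M$. For $K=F$ we get $H^{\geq1}(\fu_F;W^0M\otimes X)=0$. For $K\in\fT$ all steps of the filtration have zero $H^{\geq2}$. Hence $H^1$ is right exact along it, and
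$$
H^{\geq2}(\fu_K;W^0M\otimes X_K)=0,\qquad\colim H^1(\fu_K;W^0M\otimes X_K)=0 .
$$

The words $0^k$, $k\geq0$, span a trivial submodule $\Pi_0\subset W^0H$. Let $E\subset\Pi$ be the preimage of $W^0(H/\Q)$. Then $E$ contains $W^0H$, and
$$
0\to\Pi_0\to E\to W^0(H/\Q)\to0
$$
is exact. For $i\geq2$ the map $H^i(\Pi_0\otimes X)\to H^i(E\otimes X)$ factors through $H^i(W^0H\otimes X)=0$. Since $X$ is a direct summand of $\Pi_0\otimes X$, the space $H^i(X)$ is naturally a quotient of $H^{i-1}(W^0(H/\Q)\otimes X)$. All three statements follow. The theorem is proved.

\section{A polylogarithmic Chern character}

In this chapter $K$ is any field of characteristic zero. An {\it algebra} is a graded $E_\infty$-algebra over $\Q$ whose weight zero part is $\Q$. We work in the $\infty$-category of algebras. All maps are defined by universal properties, so they are coherently natural in $K$.

\medskip
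{\bf 1. Truncation}. Call $A$ {\it connected} if $H^i(A)_n=0$ for $i\leq0<n$. The inclusion of connected algebras has a left adjoint $A\mapsto A^\flat$. It divides a minimal model by the ideal generated by the generators of degree $\leq0$. If $B$ is connected, then the space of maps $C(\cC)\to B$ is discrete. Its points are the maps of Lie coalgebras from $\cC$ to the generators of degree one of $B$.

Let $S$ be the exterior algebra of $K^*\otimes\Q$, placed in weight and degree one. For an $S$-algebra $A$ put $\ol A=A\otimes_S\Q$. For example $\ol{C(\cG)}=C(\ol\cG)$.

The group $BK^*$ acts on $R(K)$ by tensoring with lines. Let $S[\sigma]$ be the free algebra on the quotient of $R(K)_1=C_*(BK^*)$ which retains only $H_0$ and $H_1$. Put $A[\sigma]=A\otimes_SS[\sigma]$. This is the polynomial algebra in one variable over $A$, and $BK^*$ acts on it by the translations $\sigma\mapsto\sigma+a$.

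\medskip
{\bf 2. The total Chern class}. In the category of rational motives [CD] one has $M(BGL_n)={\rm Sym}^nM(B\mathbb G_m)$. So $\bigoplus M(BGL_n)$ is the free commutative algebra on $M(B\mathbb G_m)$. Hence $c_1$ extends uniquely to a map of graded algebras $\bigoplus M(BGL_n)\to\bigoplus\Q(n)[2n]$, the Euler class.

The Euler class of the tensor product with the universal line bundle gives a $BK^*$-equivariant map
$$
c:R(K)\longrightarrow\bigoplus_nR\Gamma(B\mathbb G_{m,K},\Q(n))=\cN(K)[\sigma].
$$
The equality is the projective bundle formula. Restriction to the maximal tori shows that the coefficients of $c$ are the usual Chern classes.

By Theorem \ref{krs}, $R(K)^\flat$ has the generators $\cG(K)$ and $\sigma$. The map $C(\cG(K))\to R(K)^\flat$ lies in a discrete mapping space. So it is natural, and equivariant for the trivial action on the source. We get an equivariant identification $R(K)^\flat=C(\cG(K))[\sigma]$. For the same reason $c^\flat$ is obtained by adjoining $\sigma$ to a map of $S$-algebras
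$$
e:C(\cG(K))\longrightarrow\cN(K)^\flat .
$$
On generators it is a map of Lie coalgebras $e:\cG(K)\to\cL(K)$, equal to the identity in weight one.

\medskip
{\bf 3. The Chern character}.

\begin{proposition}\label{chern}
As a map of graded complexes, the projection $\ol{\cN(K)}\to\ol{\cN(K)^\flat}$ has a natural factorization
$$
\ol{\cN(K)}\longrightarrow C(\ol\cG(K))\stackrel{e}{\longrightarrow}\ol{\cN(K)^\flat}.
$$
\end{proposition}

{\bf Proof}. Let $A$ be one of $C(\cG(K))$, $\cN(K)$, $\cN(K)^\flat$. The complex $A_n[2n]$ has homology in degrees $\geq n$. So $\bigoplus A_n[2n]$ can be viewed as a graded simplicial commutative $\Q$-algebra.

The map $R(K)\to A[\sigma]$ is adjoint to an equivariant map of $E_\infty$-monoids from $\coprod BGL_n(K)$ to the multiplicative monoid of monic polynomials
$$
\sigma^n+c_1\sigma^{n-1}+\dots+c_n,\qquad c_i\in A_i[2i].
$$
Write such a polynomial formally as $\prod(\sigma+r_l)$, and put ${\rm ch}_j=\sum r_l^j/j!$. These are polynomials in the $c_i$. They turn products into sums, and translation by $a$ into multiplication by $\exp a$. So after group completion we get an equivariant map from the rational $K$-theory spectrum,
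$$
{\rm ch}_A:\mathbf K(K)_\Q\longrightarrow\bigoplus_nA_n[2n].
$$
It is compatible with the two maps to $\cN(K)^\flat$. For $A=\cN(K)$ it is the usual Chern character, which is an equivalence ([Bl], [L], [CD]).

The exponential identifies $C_*(BK^*;\Q)$ with $\bigoplus S_n[2n]$. So the homotopy coinvariants of the target are $\bigoplus\ol A_n[2n]$. Take the coinvariants of ${\rm ch}_{C(\cG)}\circ{\rm ch}_{\cN}^{-1}$, and keep the components which preserve the weight. The composition of this map with $e$ is the projection. The proposition is proved.

\section{The motivic realization of $\cP$}

{\bf 1. The motivic coalgebra of $F(t)$}. Let $K=F(t)$. By localization, $\cN(K)$ is a free $\cN(F)$-module on $1$ and the classes $t-a$. So $\cN(K)\otimes_{\cN(F)}\Q=\Q\oplus V[-1]$, whose minimal model is $C(\coLie(V))$. The transitivity sequence for generators gives an exact sequence
\begin{equation}\label{trans}
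0\to\cL(F)\to\cL(K)\to\coLie(V)\to Q^2(F)\to Q^2(K)\to0 ,
\end{equation}
and $Q^i(F)=Q^i(K)$ for $i\neq1,2$. The map to $\coLie(V)$ is the symbol. In particular an element of $\cL(K)$ with zero symbol is constant.

Let $p$ be a point of a smooth curve $Y$ over $F$, with a uniformizer $\pi$. Let $i$ and $j$ be the inclusions of $p$ and of its complement. By purity $i^*j_*\Q(*)$ is the exterior algebra on the class of $\pi$. So there is a map of algebras $\cN(F(Y))\to\cN(F)\otimes\Lambda(\pi)$. It gives a map of Lie coalgebras ${\rm sp}_p:\cL(F(Y))\to\cL(F)$, identical on constants, such that ${\rm sp}_p\circ\partial_p=0$.

It follows that $\cL(K)\to\cL(\ol K)$ is injective. Indeed, the kernel has zero symbol, and constants survive in every finite extension.

\medskip
{\bf 2. A combinatorial lemma}. Fix $p\in\mathbb P^1(F)$. For a tuple $x$ regular at $p$, denote by $\ol x$ its value at $p$. The {\it leading term} of $a\in K^*$ is the first term $c\pi^k$ of its expansion.

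\begin{lemma}\label{comb}
Let $\Sigma\subset K$ be a finite set of functions regular at $p$, containing $0$ and their values at $p$. Consider the tuples in $\Sigma$ whose nonzero entries are distinct. Let $\psi$ be a cyclically invariant function on such $(n+1)$-tuples, with $\psi(\partial_py)=0$ for all such $(n+2)$-tuples $y$. Suppose that the nonzero entries of $x$ have distinct leading terms, and one of them is a unit. Then $\psi(x)=\psi(\ol x)$.
\end{lemma}

{\bf Proof}. Suppose first that all nonzero entries of $x$ are units. Let $a$ be a nonconstant one, and obtain $y$ by inserting $a(p)$ next to it. The relation $\psi(\partial_py)=0$ says that $a$ can be replaced by $a(p)$. Repeating this we get the claim.

In general put $\varphi(x)=\psi(x)-\psi(\ol x)$. If $y$ satisfies the same conditions as $x$, then so does every tuple occurring in $\partial_py$, and $\varphi(\partial_py)=0$ by (\ref{res}).

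Use induction on the number $d$ of nonzero entries. Fix these entries $a_1,\dots,a_d$ in their cyclic order, and vary the numbers of zeros between them. Modulo tuples with fewer nonzero entries,
$$
\partial_p=\sum_j\bigl(v(a_j)-v(a_{j+1})\bigr)\cdot(\mbox{delete a zero between $a_j$ and $a_{j+1}$}).
$$
This is the transpose of multiplication by a linear form in a polynomial ring in $d$ variables. The form is nonzero, since not all $a_j$ are units. So the operator is surjective, and $\varphi(x)=0$. The lemma is proved.

\medskip
{\bf 3. Functional equations are motivic}.

\begin{proposition}\label{real}
For $K=F$ and $K=F(t)$ the map $e:\cG(K)\to\cL(K)$ factors through $\cP(K)$.
\end{proposition}

{\bf Proof}. View $e$ as a linear map on $\cA$. We know that it commutes with $\delta$ on generic tuples. We claim that
\begin{equation}\label{spec}
{\rm sp}_p\,e(x)=e(\Sp_px),\qquad x\in\cA_n(F(t)).
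\end{equation}
We may assume that $n\geq2$, that $x$ is regular at $p$, and that $\ol x$ is nonconstant. Put $\psi={\rm sp}_p\circ e$. For a general constant tuple $y$, relation (\ref{dec}) gives
\begin{equation}\label{step}
\psi(x)=e(y)+\sum\pm\psi(0,x_{e_1}/y_{e_1},\dots,x_{e_n}/y_{e_n}).
\end{equation}
In each term the nonzero entries have distinct leading terms. One of them is a unit, since the edges form a spanning tree.

{\it Generic tuples}. To use Lemma \ref{comb} we extend $\psi$ from generic tuples to tuples with zeros in an auxiliary way. Choose a linear map ``$\lim$'' from the $\cL_n(F)$-valued functions on $F$, taken modulo those with finite support, to $\cL_n(F)$, which is the identity on constants. Let $N$ exceed the orders of all nonzero elements of $\Sigma$. Replace the zeros of a tuple by $c_1\pi^N,\dots,c_k\pi^N$, apply $\psi$, take $\lim$ in each $c_i$, and average over the $k!$ orders of these limits.

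The resulting function kills all $\partial_py$. Indeed, $\psi$ does so for generic $y$. The only additional terms come from adjacent zeros, and they cancel after averaging.

Let $x$ be generic. Translate the terms of (\ref{step}) by a high power of $\pi$, so that they have no zero entries. By Lemma \ref{comb} their values depend only on their reductions. So $\psi(x)$ depends only on $\ol x$.

To compute it, take $x=\ol x+\pi y$ and apply (\ref{dec}) to the pair $(x,\ol x)$. All terms on the right are generic and reduce to $(0,1,\dots,1)$. So $\psi$ is symmetric in their last $n$ entries, and it kills them by a shuffle relation. This proves (\ref{spec}) for generic $x$.

{\it All tuples}. Every tuple over $F$ is a specialization of a generic one. So $e:\cA(F)\to\cL(F)$ commutes with $\delta$. This holds for every algebraically closed field, hence also for $F(t)$, since $\cL(F(t))$ embeds in $\cL(\ol{F(t)})$. Now $\psi$ itself satisfies the hypothesis of Lemma \ref{comb}. So the right hand side of (\ref{step}) equals $e(\ol x)$, by (\ref{dec}) for $(\ol x,y)$. This proves (\ref{spec}).

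Let $r\in\cA_n(F(t))$, $n\geq2$, have zero cobracket in $\Lambda^2\cP$. Then $e(r)$ has zero symbol, so it is constant. By (\ref{spec}), $e(\Sp_0r)=e(\Sp_1r)$. So $e$ factors through $\cP(F)$. For $F(t)$ we pass again to the algebraic closure. The proposition is proved.

\section{Proof of the main theorem}

{\bf 1. Generators}. Replace $\cN(K)$ by its minimal model. Let $J(K)$ be the kernel of $\ol{\cN(K)}\to\ol{\cN(K)^\flat}$. It is the ideal generated by $Q^{\leq0}(K)$.

Let $\cL'$ be the image of $\cP(F)$ in $\cL(F)$. We prove by induction on the weight $n$ that $Q^{\geq1}(F)=\cL'$. This is clear for $n=1$.

Filter $J(F)$ by the number of factors from $Q^{\leq0}$, and then by their total degree. In weight $n$ the filtration is finite. By the induction hypothesis its quotients are complexes $C(\ol{\cL'};X)[q]$ with $q\geq0$. So $H^{\geq2}(J(F))_n=0$ by Theorem \ref{van}a). Hence $\ol{\cN(F)}\to\ol{\cN(F)^\flat}$ is surjective on cohomology in weight $n$. By Proposition \ref{chern} the same is true for the inclusion
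$$
C(\ol{\cL'})_n\longrightarrow\ol{\cN(F)^\flat}_n .
$$
This inclusion is injective on $H^1$, since there is nothing in degree zero. The source has no higher cohomology, again by Theorem \ref{van}a). So it is a quasiisomorphism. Its cokernel is $Q^{\geq1}_n(F)/\cL'_n$, with zero differential. Therefore this space is zero.

This proves part b) of Theorem \ref{main} and the surjectivity in part a).

\medskip
{\bf 2. Relations}. Let $\cI$ be the kernel of $\cP(F)\to\cL(F)$. By Lemma \ref{line}, Proposition \ref{real} and (\ref{trans}), for every $K\in\fT$
$$
\cL(K)=\cP(K)/\cI,\qquad\ol{\cN(K)^\flat}=C(\ol\cL(K)).
$$
Notice that $\cI$ does not depend on $K$. This is where we need the curves to be rational.

Let $B(K)$ be the kernel of $C(\ol\cP(K))\to C(\ol\cL(K))$. Proposition \ref{chern} gives a natural map $\ol{\cN(K)}\to C(\ol\cP(K))$ over $C(\ol\cL(K))$. Let $\Gamma(K)$ be its cone. It is also the cone of the induced map $J(K)\to B(K)$.

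Filter $J(K)$ as above, and apply Theorem \ref{van}b), c) with the coideal $\cI$. We get
$$
H^3(J(K))=0,\qquad\colim_{K\in\fT}H^2(J(K))=0 .
$$
So there is a natural exact sequence
$$
H^2(J(K))\to H^2(B(K))\to H^2(\Gamma(K))\to0 .
$$
The surjection factors through $H^2(C(\ol\cP(K)))$. The colimit of these spaces is zero by Theorem \ref{van}c), applied with the zero coideal. Therefore $\colim H^2(\Gamma(K))=0$, and
\begin{equation}\label{final}
\colim_{K\in\fT}H^2(B(K))=0 .
\end{equation}

Suppose that $\cI\neq0$, and let $z\neq0$ be an element of the lowest weight in it. Since $\cI$ is a coideal, $\delta z=0$. So $z\wedge\Cor(0,1,t)$ is a $2$-cocycle of $B(F(t))$.

The symbol gives a natural map
$$
B^2(K)=\cI\wedge\ol\cP(K)\longrightarrow\cI\otimes\coLie(V).
$$
It kills the coboundaries, because $B^1(K)=\cI$ consists of constants. It sends our cocycle to a nonzero element. The transition maps of the target are injective, so this element survives in the colimit. This contradicts (\ref{final}). Thus $\cI=0$, and Theorem \ref{main} is proved.

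\medskip
{\bf 3. Proof of Corollary \ref{kth}}. A generator of degree $\leq0$ and of the lowest weight gives a nonzero cohomology class. So the hypothesis implies that $Q^{\leq0}(\ol k)=0$ in weights $<n$. By Theorem \ref{main} the minimal model of $\cN(\ol k)$ then maps onto $C(\cP(\ol k))$, and in weight $n$ the kernel lies in degrees $\leq0$. So this map is an isomorphism on $H^i$ in weight $n$ for $i\geq1$, and it is Galois equivariant. Rational $K$-theory satisfies Galois descent, and taking invariants is exact on discrete Galois modules over $\Q$. The corollary is proved.

\end{document}
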